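\documentclass[10pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Var}{Var}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\s}{\sigma}
\newcommand{\ZG}{Z_{\mathrm{G}}}
\newcommand{\ZS}{Z_{\mathrm{sph}}}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title{A critical CLT for the free energy of sparse spin glasses and block models}
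\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the critical fluctuations of Ising spin systems on random graphs of bounded average degree. The normalized partition function $Z$ that we study includes the diluted spin glass, its bipartite version, and the likelihood ratio of the stochastic block model with two communities. At the critical point, $\log Z$ is asymptotically Gaussian with variance $\frac16\log n$, under both the null and the planted law. Throughout the critical window we compare $Z$ with the partition function of a spherical spin glass. The Gaussian to Tracy--Widom transition, known for spherical models from edge CLTs for log determinants, therefore also takes place on sparse graphs. For the block model at the Kesten--Stigum threshold, we show that the optimal test has error $n^{-1/48+o(1)}$ and that the optimal correlation with the communities is of order $n^{-1/6}$.
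\end{abstract}

\section{Introduction}
\subsection{Background}
The log determinant of a large random matrix, evaluated at the edge of the spectrum, has Gaussian fluctuations of order $\sqrt{\log n}$. This was proved by Johnstone, Klochkov, Onatski, and Pavlyshyn for Wigner matrices \cite{JKOP1}, by Lambert and Paquette for Gaussian beta ensembles \cite{LP}, and by Collins-Woodfin and Le for Laguerre ensembles \cite{CL1} (see \cite{BMP} for general potentials). Two applications motivated \cite{JKOP1,CL1}: testing for a spike of critical strength, and the free energy of a spin glass at its critical temperature. These concern the same random variable, since the likelihood ratio of a spiked model is a normalized partition function. For spherical spins this variable depends only on the eigenvalues. The edge CLTs then give Gaussian fluctuations of variance $\frac16\log n$ at the critical point, and a transition to the Tracy--Widom law just beyond it \cite{JKOP2,Landon,CL2}.

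Both questions have classical versions on sparse random graphs, namely community detection at the Kesten--Stigum threshold and the diluted spin glass at its critical temperature. There the partition function is not a spectral quantity, and the extreme eigenvalues of the adjacency matrix are caused by vertices of high degree and have no bearing on the phase transition. In this paper we show that the laws derived from the edge log determinant hold for these models all the same.

\vspace{0.1in}
\noindent\textbf{Sparse spin systems:}
Fix $K\geq1$ and split $[n]=\{1,\dots,n\}$ into species $I_1,\dots,I_K$ of sizes $n_s$, where each $n_s/n$ has a positive limit. Let $\Delta=\Delta(n)$ be a symmetric $K\times K$ matrix with nonnegative entries that converges to an irreducible matrix, and set
\[
B_{ij}=\Delta_{ss'}/n\qquad\text{for }i\in I_s,\ j\in I_{s'}.
\]
We normalize $\Delta$ so that the largest eigenvalue of $B$ is $1$. The main cases are \emph{one species}, where $B_{ij}=1/n$, and the \emph{bipartite} case, where $K=2$ and $B_{ij}$ equals $(n_1n_2)^{-1/2}$ between the species and $0$ within them.

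Fix $\theta_*<1$. Let $\nu$ be a finite measure on $[-\theta_*,\theta_*]$ and let $g\geq0$. Both may depend on $n$. Independently for each pair $i<j$, let $\Xi_{ij}$ be a Poisson process of intensity $B_{ij}\nu$, and let $G_{ij}$ be an independent standard Gaussian. We regard the points of $\Xi_{ij}$ as marked edges between $i$ and $j$. Put $m_r=\int\theta^r\,d\nu+g\one\{r=2\}$ and, for $\s\in\{\pm1\}^n$,
\begin{equation}\label{eq:model}
W(\s)=\prod_{i<j}\Big[e^{(\sqrt{gB_{ij}}\,G_{ij}-m_1B_{ij})\s_i\s_j-gB_{ij}/2}\prod_{\theta\in\Xi_{ij}}(1+\theta\s_i\s_j)\Big],
\qquad Z=2^{-n}\sum_\s W(\s).
\end{equation}
Then $\EE W(\s)=1$. We call the law $\PP$ of the disorder the \emph{null} law, and $d\PP_1=Z\,d\PP$ the \emph{planted} law. The phase transition occurs at $t=1$, where
\[
t:=m_2=g+\int\theta^2\,d\nu .
\]
There are three basic examples.
\begin{itemize}
\item \emph{Diluted spin glass} \cite{VB}. Let $J$ be bounded and symmetric, let $\nu$ be $d$ times the law of $\tanh(\beta J)$, and let $g=0$. Then $\log Z$ is the free energy $\log\sum_\s\exp(\beta\sum_{e=ij}J_e\s_i\s_j)$ minus the explicit term $n\log2+\sum_e\log\cosh(\beta J_e)$, and $t=d\,\EE\tanh^2(\beta J)$.
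\item \emph{Stochastic block model}. Let $\nu=d\delta_\theta$ and $g=0$. Under $\PP_1$, one draws uniform labels $\s^*$ and joins $i$ to $j$ at rate $dB_{ij}(1+\theta\s_i^*\s_j^*)$. Here $Z$ is the likelihood ratio against the graph without communities, and $t=d\theta^2$.
\item \emph{Gaussian model}. The choice $\nu=0$, $g=t$ is the Sherrington--Kirkpatrick (SK) model with $K$ species. We denote its partition function by $\ZG$.
\end{itemize}
We also need the \emph{spherical model}. With additional independent standard Gaussians $G_{ii}$, let
\begin{equation}\label{eq:sph}
H(x)=\sum_{i<j}\sqrt{tB_{ij}}\,G_{ij}x_ix_j+\sum_i\sqrt{tB_{ii}/2}\,G_{ii}x_i^2,\qquad
\ZS=\int e^{H(x)-\frac12\Var H(x)}\,dx,
\end{equation}
where $dx$ is the uniform probability measure on the product of the spheres $\sum_{i\in I_s}x_i^2=n_s$. It is a function of a GOE spectrum for one species and of an LOE spectrum in the bipartite case.

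\vspace{0.1in}
\noindent\textbf{Motivation and related research:}
The threshold $d\theta^2=1$ for the block model was predicted in \cite{DKMZ} and established by Mossel, Neeman, and Sly \cite{MNS1,MNS2} and Massouli\'e \cite{Mas}. For fixed $t<1$ the null and planted laws are contiguous and $Z$ is determined asymptotically by the short cycles. For fixed $t>1$ one can find labels that are positively correlated with $\s^*$. For the diluted spin glass, the fluctuations at fixed $t<1$ were obtained by Guerra and Toninelli \cite{GT} and K\"osters \cite{Kos}. The limiting variance in these results diverges as $t\to1$. To our knowledge, the behavior of $\log Z$ at and around $t=1$ was not known for either model.

On the complete graph with Ising spins, the critical variance $\frac16\log n$ was predicted by Aspelmeier \cite{Asp}. After progress in \cite{ChenLam,DK,Sch}, Du and Huang recently determined the critical fluctuations of the free energy \cite{DH1} and the critical overlap distribution \cite{DH2}. Cheng, Liu, Shao, and Xu \cite{CLSX} studied the critical window and universality in the law of the SK couplings. In a sparse graph, each spin interacts with a bounded number of others through couplings of order one. The local fields are then far from Gaussian, and the moments $m_r$ with $r\geq3$ do not tend to zero.

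\subsection{Main result}
Our first theorem describes the critical point for every model of the form \eqref{eq:model}.

\begin{theorem}[CLT at the critical point]\label{thm:clt}
Suppose that $t=1+O(n^{-1/2})$. Then, in distribution,
\[
\frac{\log Z+\frac1{12}\log n}{\sqrt{\frac16\log n}}\to\cN(0,1)\quad\text{under }\PP,\qquad
\frac{\log Z-\frac1{12}\log n}{\sqrt{\frac16\log n}}\to\cN(0,1)\quad\text{under }\PP_1 .
\]
Moreover, uniformly in $a\in[0,1]$,
\begin{equation}\label{eq:hell}
\log\EE Z^a=-\frac{a(1-a)}{12}\log n+O(\log\log n).
\end{equation}
\end{theorem}

The second theorem covers the whole critical window and a range well beyond it. Let $\av{\cdot}$ denote the average over independent replicas $\s^1,\s^2,\dots$ drawn with probability proportional to $W$. The overlap $R_{12}\in\mathbb R^K$ has coordinates $n^{-1}\sum_{i\in I_s}\s^1_i\s^2_i$, and similarly for other pairs of replicas. Define
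\begin{equation}\label{eq:Lambda}
\Lambda(z)=-\frac12\sum_{r\geq3}\binom zr\big(\log\det(I-m_rB)+m_r\tr B\big).
\end{equation}
Since $|m_r|\leq t\theta_*^{r-2}$ and $B$ has rank at most $K$, this function is entire and locally bounded, uniformly in large $n$, when $t\leq1+o(1)$. It vanishes at $0$ and at $1$.

\begin{theorem}[Comparison through the critical window]\label{thm:compare}
Suppose that
\begin{equation}\label{eq:range}
t\leq1+n^{-1/4}(\log n)^{-5},
\end{equation}
and take the Gaussian and spherical models with the same $B$ and $t$. Let $f$ be a fixed bounded Lipschitz function of finitely many rescaled overlaps $n^{1/3}R_{\alpha\alpha'}$. Uniformly for $z$ in compact subsets of the strip $0\leq\re z\leq1$,
\begin{align}
\EE[Z^z\av f]&=e^{\Lambda(z)}\,\EE[\ZG^z\av f_{\mathrm G}]+o(\EE Z^{\re z}),\label{eq:compG}\\
\EE Z^z&=e^{\Lambda(z)-\frac14z(z-1)t\tr B}\,\EE\ZS^z+o(\EE Z^{\re z}).\label{eq:compS}
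\end{align}
\end{theorem}

Taking $z=iy/s_n$ and $z=1+iy/s_n$ in \eqref{eq:compS} shows the following. For any centering $c_n$ and any scale $s_n\to\infty$, the variables $(\log Z-c_n)/s_n$ and $(\log\ZS-c_n)/s_n$ have the same limits in distribution, under the null laws and under the planted laws. For one species, the result of \cite{JKOP2} then gives an explicit law.

\begin{corollary}[Gaussian to Tracy--Widom transition]\label{cor:tw}
Suppose that $K=1$ and $\sqrt t=1+bn^{-1/3}\sqrt{\log n}$ for a fixed $b\in\mathbb R$, and let $b_+=\max(b,0)$. Then, under $\PP$,
\[
\frac{\log Z+\frac16b_+^3(\log n)^{3/2}+\frac1{12}\log n}{\sqrt{\frac16\log n}}\to\cN(0,1)+\sqrt{\tfrac32}\,b_+\mathrm{TW}_1,
\]
where the Gaussian and the GOE Tracy--Widom variable are independent.
\end{corollary}

In the same way, the transition for the bipartite spherical model, which Collins-Woodfin and Le \cite{CL2} derived from their Laguerre edge CLT, holds for the diluted bipartite Ising model. Also, by \eqref{eq:compG} with $z=0$, every weak limit theorem for the law of $n^{1/3}R_{12}$ in the SK model (see \cite{DH2}) holds for the diluted spin glass with the same $t$.

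We state the statistical consequences for the usual block model on simple graphs. There $\s^*$ is uniform on $\{\pm1\}^n$ and, given $\s^*$, the edges are present independently with probabilities $d(1+\theta\s_i^*\s_j^*)/n$.

\begin{theorem}[The block model at the Kesten--Stigum threshold]\label{thm:sbm}
Fix $d>1$ and $\theta$ with $d\theta^2=1$.
\begin{enumerate}[(i)]
\item The log likelihood ratio of the block model against the Erd\H os--R\'enyi graph $G(n,d/n)$ satisfies both CLTs of Theorem \ref{thm:clt}.
\item The smallest possible sum of the two error probabilities of a test between these models is $n^{-1/48+o(1)}$.
\item The maximum of $\EE\big(n^{-1}\sum_i\hat\s_i\s_i^*\big)^2$, over all estimators $\hat\s\in\mathbb R^n$ that are functions of the graph and satisfy $\sum_i\hat\s_i^2=n$, is $\Theta(n^{-1/3})$.
\end{enumerate}
\end{theorem}

The proofs interpolate between the sparse and the Gaussian model with $t$ held fixed. The derivative along this path involves only overlaps of three or more replicas. These remain of size $n^{-1/2}$ at the critical point, as long as $R_{12}$ is much smaller than $n^{-1/4}$. The second moment method does not give such a bound on $R_{12}$, and our main estimate, Proposition \ref{prop:unif}, supplies it with a tail of the form $\exp(-cnx^3)$.

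Several tools are taken from earlier work. The expansions follow Talagrand's cavity method \cite{Tal}, and multi-overlaps were used for the diluted model in \cite{GT}. The overlap bound in the Gaussian model adapts the information-percolation argument of Abbe and Boix-Adser\`a \cite{AB} (see also \cite{PW}). That argument needs symmetric marks, so it does not apply to the block model. We carry the bound along the interpolation while lowering its exponent, in the spirit of Lata{\l}a's argument \cite{Tal}. The relation between Ising and spherical spins through a random rotation goes back to Comets \cite{Com}, and its use at the critical point is due to Du and Huang \cite{DH1}. We prove what we need from these methods. The only random matrix limit theorem that we quote is the one used in Corollary \ref{cor:tw}.

\subsection{Organization of this paper}
Section \ref{sec:setup} contains the differentiation formulas and cavity estimates, and states the overlap bound. Assuming this bound, we analyze the Gaussian model in Section \ref{sec:gauss} and prove \eqref{eq:compG} and Theorem \ref{thm:clt} in Section \ref{sec:compare}. The overlap bound is proved in Section \ref{sec:unif}. Section \ref{sec:sph} treats the spherical model, and Section \ref{sec:sbm} proves Theorem \ref{thm:sbm}. Two technical lemmas are proved in the Appendix.

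\section{Set-up and preliminary lemmas}\label{sec:setup}
\subsection{Remarks on notation}
We assume \eqref{eq:range} from now on, take $n$ large, and write $\tau=(t-1)_+$. The number $z$ lies in a fixed compact subset of the strip $0\leq\re z\leq1$, and $a=\re z$. The positive constants $C,c$ and all error terms may depend on this set, on $\theta_*$, on the species structure, and on the number $k$ of replicas in use. They are uniform in $\nu$ and $g$.

For a function $F$ of finitely many replicas, we write
\[
\sE_zF=\EE[Z^z\av F].
\]
Thus $|\sE_zF|\leq\sE_a|F|$ and $\sE_a1\leq1$, and $\sE_1$ is the expectation under the planted law.

\subsection{Set-up}
For a finite set $T$ of replicas, let
\[
\s_i^T=\prod_{\alpha\in T}\s_i^\alpha,\qquad R_{T,s}=\frac1n\sum_{i\in I_s}\s_i^T,\qquad |R_T|=\sum_{s=1}^K|R_{T,s}|\leq1,\qquad h_i^T=\sum_{j\neq i}B_{ij}\s_j^T .
\]
Note that $|h_i^T|\leq C(|R_T|+n^{-1})$. On the space of vectors that are constant on each species, $B$ has orthonormal eigenvectors $e_1,\dots,e_K$ with eigenvalues $\mu_1\geq\dots\geq\mu_K$, and $B$ vanishes on the orthogonal complement. All entries of these vectors are $O(n^{-1/2})$. By the Perron--Frobenius theorem, $\mu_1=1$, the entries of $e_1$ can be taken to be at least $cn^{-1/2}$, and $-1\leq\mu_p\leq1-c$ for $p\geq2$. With $Y_{T,p}=\sum_ie_p(i)\s_i^T$ we have
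\begin{equation}\label{eq:Y}
\sum_pY_{T,p}^2=\Theta(n|R_T|^2),\qquad 2\sum_{i<j}B_{ij}\s_i^T\s_j^T=\sum_p\mu_p(Y_{T,p}^2-1).
\end{equation}

We encode the disorder by the measure $\pi(d\theta)=\theta^2\nu(d\theta)+g\delta_0(d\theta)$, which has mass $t$. Define
\[
\cL\phi=\int\frac{\phi(\theta)-\phi(0)-\theta\phi'(0)}{\theta^2}\,\pi(d\theta),
\]
where the integrand is $\phi''(0)/2$ at $\theta=0$. Then $\cL$ annihilates affine functions and $\cL\theta^r=m_r$ for $r\geq2$.

Let $F$ depend on the replicas $1,\dots,k$. Suppose that we give one pair $ij$ additional independent disorder with measure $u\pi$, and put $x=\s_i\s_j$. By It\^o's formula and the formula for the generator of a Poisson process, the derivative of $\sE_zF$ in $u$ is
\begin{equation}\label{eq:gen}
\EE\Big[Z^z\,\cL\Big\{\Big\langle F\prod_{\alpha\leq k}(1+\theta x^\alpha)\Big\rangle(1+\theta\av x)^{z-k}\Big\}\Big]
=\sum_{|T|\geq2}c_T\,m_{|T|}\,\sE_z[F\s_i^T\s_j^T].
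\end{equation}
The sum comes from the binomial series. It runs over $T=T_0\cup\{k+1,\dots,k+\ell\}$ with $T_0\subset[k]$ and $\ell\geq0$, and $c_T=\binom{z-k}{\ell}$. The coefficients grow at most polynomially and $|m_r|\leq t\theta_*^{r-2}$. Using this and Vandermonde's identity, we have
\begin{equation}\label{eq:coef}
\sum_{|T|\geq2}|c_Tm_{|T|}|\leq C,\qquad\sum_{|T|=r}c_T=\binom zr,
\end{equation}
and the tails of the first series are uniformly small.

Our interpolation is $\pi_u=(1-u)t\delta_0+u\pi$ for $u\in[0,1]$, and we write $\sE^u_z$ for the corresponding functional. It joins the Gaussian model to the given one. Along it $m_2=t$ is constant, while $m_r$ is replaced by $um_r$ for $r\geq3$. By \eqref{eq:gen} and \eqref{eq:Y},
\begin{equation}\label{eq:interp}
\partial_u\sE^u_zF=\frac12\sum_{|T|\geq3}c_T\,m_{|T|}\sum_p\mu_p\,\sE^u_z[F(Y_{T,p}^2-1)].
\end{equation}
The proof has four steps.
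\begin{enumerate}
\item A cavity expansion evaluates the terms of \eqref{eq:interp}, with errors governed by $n|R_{12}|^4$.
\item Under the planted law, $n|R_{12}|^3$ has an exponential moment. By Jensen's inequality this controls the errors under $\sE_a$, even when $a$ tends to zero at a suitable rate.
\item We compute $\EE\ZG^z$ by differentiating in the temperature, and we pass to $Z$ by integrating \eqref{eq:interp}.
\item A truncated second moment over random rotations compares $\ZG$ with $\ZS$.
\end{enumerate}

\subsection{Properties of multi-overlaps}
\begin{lemma}\label{lem:multi}
The following hold for every realization of the disorder and every $T$ with $|T|\geq2$.
\begin{enumerate}[(i)]
\item For all $s$ and $\la\geq0$, we have $\av{\cosh(\la nR_{T,s})}\leq\av{\cosh(\la nR_{12,s})}$.
\item Given $k$, there is $T'\subset[k+4]$ with $|T'|\geq\min(|T|,4)$ such that $\av{F|R_T|^2}\leq K\av{F|R_{T'}|^2}$ for every $F\geq0$ depending on the replicas $1,\dots,k$.
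\end{enumerate}
\end{lemma}
\begin{proof}
Write $\s_D=\prod_{i\in D}\s_i$ for $D\subset[n]$. The function $\cosh(\la\sum_{i\in I_s}\s_i)$ is a combination of the $\s_D$ with nonnegative coefficients, and $\av{\s_D}^{|T|}\leq\av{\s_D}^2$. This gives (i). For (ii), let $T_0=T\cap[k]$ and $\ell=|T\setminus[k]|$. If $\ell\leq4$, we relabel the replicas. Otherwise,
\[
\av{FR_{T,s}^2}=n^{-2}\sum_{i,j\in I_s}\av{F\s_i^{T_0}\s_j^{T_0}}\av{\s_i\s_j}^\ell\leq\av F\,n^{-2}\sum_{i,j\in I_s}\av{\s_i\s_j}^4,
\]
and we take $T'=\{k+1,\dots,k+4\}$.
\end{proof}
In view of (ii), we measure errors by the quantity $\rho\geq 0$ defined by
\[
\rho^2=n^{-2}+\sum_{T\subset[k+4],\ |T|\geq2}|R_T|^2 .
\]

\subsection{Preliminary lemmas from the cavity method}
Fix a vertex $i$. Let $\sE^{(v)}_z$ refer to the model in which the disorder measure of each pair containing $i$ is multiplied by $v\in[0,1]$. At $v=0$ the spins at $i$ are uniform and independent of everything else. By \eqref{eq:gen},
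\begin{equation}\label{eq:vertex}
\partial_v\sE_z^{(v)}F=\sum_{|T|\geq2}c_T\,m_{|T|}\,\sE_z^{(v)}[F\s_i^Th_i^T].
\end{equation}
By \eqref{eq:coef} and Gr\"onwall's inequality, for $F\geq0$ depending on a bounded number of replicas,
\begin{equation}\label{eq:comparable}
\sE_a^{(v)}F\leq C\,\sE_aF .
\end{equation}
The following expansion is proved in the Appendix.

\begin{lemma}\label{lem:cavity}
Let $F$ be a function of $k$ replicas that does not depend on the spins at $i$, and let $S\subset[k]$ with $|S|\geq2$. Then
\[
\sE_z[F\s_i^S]=m_{|S|}\,\sE_z[Fh_i^S]+O\big(\sE_a[|F|\rho^2]\big).
\]
\end{lemma}

\begin{lemma}\label{lem:two}
Let $f$ and $\bar f\geq|f|$ be functions of $k$ replicas, and let $\omega\in[0,1]$. Suppose that for each $i$ there is a function $f_i$ of these replicas, not depending on the spins at $i$, with $|f-f_i|\leq(\rho^2+\omega)\bar f$. Let $S\subset[k]$ with $|S|\geq2$, and let $Y=Y_{S,p}$. Then
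\begin{equation}\label{eq:two}
(1-m_{|S|}\mu_p)\,\sE_z[fY^2]=\sE_zf+O\Big(\sE_a\big[\bar f\,\big(\sqrt n\,|Y|(\rho^2+\omega)+\rho+\omega\big)\big]\Big).
\end{equation}
If $|S|\geq3$ or $p\geq2$, then $1-m_{|S|}\mu_p\geq c$. If in addition $f=\bar f$ and $\omega=0$, then
\begin{equation}\label{eq:massive}
\sE_a[fY^2]\leq C\,\sE_a[f(1+n\rho^4)].
\end{equation}
\end{lemma}
\begin{proof}
Put $e=e_p$ and $Y_i=Y-e(i)\s_i^S$, so that $Y^2=1+\sum_ie(i)\s_i^SY_i$. In the $i$th term we replace $f$ by $f_i$, apply Lemma \ref{lem:cavity} with $F=f_iY_i$, and then restore $f$. Since $\sum_i|e(i)|\leq\sqrt n$ and $|Y_i|\leq|Y|+Cn^{-1/2}$, we obtain
\[
\sE_z[fY^2]=\sE_zf+m_{|S|}\,\sE_z\Big[f\sum_ie(i)Y_ih_i^S\Big]+O\big(\sE_a[\bar f(\sqrt n|Y|+1)(\rho^2+\omega)]\big).
\]
Now \eqref{eq:two} follows from $\rho\leq C$ and
\[
\sum_ie(i)Y_ih_i^S=\mu_pY^2-Y\sum_ie(i)B_{ii}\s_i^S-\sum_ie(i)^2\s_i^Sh_i^S=\mu_pY^2+O(\rho).
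\]
The lower bound on $1-m_{|S|}\mu_p$ holds because $t\leq1+o(1)$, $|m_r|\leq t\theta_*$ for $r\geq3$, and $\mu_p\leq1-c$ for $p\geq2$. To get \eqref{eq:massive}, use $\sqrt n|Y|\rho^2\leq\delta Y^2+\delta^{-1}n\rho^4$ with a small constant $\delta$.
\end{proof}

We now state the main estimate. Its proof is in Section \ref{sec:unif} and uses nothing from Sections \ref{sec:gauss} and \ref{sec:compare}.

\begin{proposition}\label{prop:unif}
We have $\sE_1\exp(cn|R_{12}|^3)\leq C\exp(Cn\tau^3)$.
\end{proposition}

To apply it, we fix the scales
\begin{equation}\label{eq:scales}
q=(\log n)^4\max(\tau,n^{-1/3}),\qquad a_n=\frac{(\log n)^2}{nq^3}.
\end{equation}
Then $a_n\leq(\log n)^{-10}$, and $nq^4\to0$ by \eqref{eq:range}.

\begin{corollary}\label{cor:tail}
There is $c_1>0$ such that, with $\e_a=n^3\exp(-c_1anq^3)$, the following hold for $a\in[a_n,1]$ and for every model \eqref{eq:model} with $m_2\leq t$:
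\[
n^2\,\sE_a\one\{\rho>q\}\leq\e_a,\qquad\qquad \sE_aY_{S,p}^2\leq C(\sE_a1+\e_a)\quad\text{if $|S|\geq3$, or if $|S|=2$ and $p\geq2$}.
\]
The second bound is uniform in $S$.
\end{corollary}
\begin{proof}
We have $\la x\leq cx^3+C\la^{3/2}$ for $x\geq0$. Hence Lemma \ref{lem:multi}(i) and Proposition \ref{prop:unif} give $\sE_1\cosh(\la nR_{T,s})\leq C\exp(Cn(\la^{3/2}+\tau^3))$. Markov's inequality, with $\la$ a small multiple of $q^2$, yields $\sE_1\one\{\rho>q\}\leq Ce^{-cnq^3}$. For any set $A$ of replica configurations, Jensen's inequality gives $\sE_a\one_A\leq\EE(Z\av{\one_A})^a\leq(\sE_1\one_A)^a$. This proves the first bound. The second follows from \eqref{eq:massive} and $nq^4\leq1$ when $S\subset[4]$, and then from Lemma \ref{lem:multi}(ii) for all $S$.
\end{proof}

\section{CLT for the Gaussian model}\label{sec:gauss}
In this section $\nu=0$ and $g=u\in[0,t]$. We write $M_u(z)=\EE Z^z$ and $Y_p=Y_{12,p}$. Formula \eqref{eq:gen} with $k=0$ gives
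\begin{equation}\label{eq:ode}
\partial_uM_u(z)=\frac{z(z-1)}4\sum_p\mu_p\,\sE_z[Y_p^2-1],\qquad M_0(z)=1 .
\end{equation}
Only the term $p=1$ is large. Close to $u=1$ we control it with one more order of the cavity expansion, which has a favorable sign.

\begin{lemma}\label{lem:cubic}
For $a\in[0,1]$, and with $k=4$ in the definition of $\rho$,
\[
\sum_p\mu_p(1-u\mu_p)\,\sE_aY_p^2+(2-a)u^2\sum_i\sE_a[h_i^{12}h_i^{13}h_i^{23}]=M_u(a)\tr B+O\big(\sE_a[n\rho^4+\rho]\big).
\]
Each term of the second sum is nonnegative.
\end{lemma}
\begin{proof}
Only sets with $|T|=2$ occur in \eqref{eq:vertex}, so all sums are finite. Consider $\phi(v)=\sE_a^{(v)}[\s_i^{12}h_i^{12}]$. At $v=0$, a term vanishes unless all of its spins at $i$ cancel. Thus $\phi(0)=0$, and only $T=\{1,2\}$ contributes to $\phi'(0)$. In $\phi''(0)$ the two sets must be $\{1,3\}$ and $\{2,3\}$, in either order, and the product of their coefficients is $a-2$. By \eqref{eq:comparable}, $\phi'''=O(\sE_a\rho^4)$. Therefore
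\[
\sE_a[\s_i^{12}h_i^{12}]=u\,\sE_a^{(0)}[(h_i^{12})^2]-(2-a)u^2\,\sE^{(0)}_a[h_i^{12}h_i^{13}h_i^{23}]+O(\sE_a\rho^4).
\]
If $F$ does not depend on the spins at $i$, then \eqref{eq:vertex} vanishes at $v=0$, so $\sE_a^{(0)}F=\sE_aF+O(\sE_a[|F|\rho^2])$. We may thus replace $\sE_a^{(0)}$ by $\sE_a$. We sum over $i$, using \eqref{eq:Y} and $\sum_i(h_i^{12})^2=\sum_p\mu_p^2Y_p^2+O(\rho)$, and obtain the identity. Finally, $\av{h_i^{12}h_i^{13}h_i^{23}}$ is the trace of the cube of the positive semidefinite matrix $(\sqrt{B_{ij}B_{ij'}}\av{\s_j\s_{j'}})_{j,j'\neq i}$.
\end{proof}

Let $\chi(u)=\min\{1/(1-u)_+,\,nq^2\}$ and $L=nq^3(\log n)^{-4}$. Then $\chi\geq1$, $a_nL\to0$, and
\[
\int_0^t\chi(u)\,du\leq C\log n+nq^2\tau\leq CL .
\]

\begin{lemma}\label{lem:susc}
Uniformly in $a\in[a_n,1]$ and $u\in[0,t]$,
\[
M_u(a)\geq(1-o(1))e^{-CaL},\qquad\e_a\leq n^{-10}M_u(a),\qquad\sE_aY_1^2\leq C\chi(u)M_u(a).
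\]
\end{lemma}
\begin{proof}
Put $\bar M_u=M_u(a)+\e_a$. Corollary \ref{cor:tail} gives $\sE_aY_1^2\leq Cnq^2\bar M_u$. Together with Lemma \ref{lem:cubic}, it also gives $(1-u)\sE_aY_1^2\leq C\bar M_u$. Hence $\sE_aY_1^2\leq C\chi(u)\bar M_u$. By \eqref{eq:ode}, $\partial_u\bar M_u\geq-Ca\chi(u)\bar M_u$, so $\bar M_u\geq e^{-CaL}$. Since $L\ll nq^3$ and $anq^3\geq(\log n)^2$, we have $\e_ae^{CaL}\leq\exp(-c(\log n)^2)$. The three claims follow.
\end{proof}

\begin{lemma}\label{lem:gaussclt}
Suppose that $t=1+O(n^{-1/2})$. Then \eqref{eq:hell} holds for $\ZG$, uniformly in $a\in[a_n,1]$. Moreover, for $z=a+iy/\sqrt{\log n}$ with $a\in\{a_n,1\}$ and $y\in\mathbb R$ fixed,
\begin{equation}\label{eq:char}
\EE\ZG^z=\exp\Big(\frac{z(z-1)}{12}\log n\Big)+o(1).
\end{equation}
\end{lemma}
\begin{proof}
Here $q=n^{-1/3}(\log n)^4$ and $t>1-q$. By Lemma \ref{lem:susc} and Corollary \ref{cor:tail}, $\sE_a[n\rho^2]\leq C\chi(u)M_u(a)$. For $u\leq1-q$, \eqref{eq:two} with $f=1$ then gives
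\[
(1-u)\,\sE_zY_1^2=M_u(z)+O\big(\sE_a[n\rho^3+\rho]\big)=M_u(z)+O\Big(\frac{q}{1-u}M_u(a)\Big).
\]
Let $\eta(u)=1+q(1-u)^{-2}$ for $u\leq1-q$, and $\eta(u)=\chi(u)$ otherwise. Equation \eqref{eq:ode} becomes
\begin{equation}\label{eq:ode2}
\partial_uM_u(z)=\frac{z(z-1)}4\Big[\frac{\one\{u\leq1-q\}}{1-u}M_u(z)+O\big(\eta(u)M_u(a)\big)\Big].
\end{equation}
We have
\[
\int_0^{1-q}\frac{du}{1-u}=\frac13\log n+O(\log\log n),\qquad\int_0^t\eta\leq C+\log(nq^3)+nq^2\tau=O(\log\log n).
\]
For $z=a$, we divide \eqref{eq:ode2} by $M_u(a)$ and integrate to get \eqref{eq:hell}. For the values of $z$ in \eqref{eq:char}, we have $\re[z(z-1)]\leq0$, $|z(z-1)|=O((\log n)^{-1/2})$, and $M_u(a)\leq1$. Solving \eqref{eq:ode2} as a linear equation gives \eqref{eq:char} with error $O(\log\log n/\sqrt{\log n})$.
\end{proof}

\section{Expressing \texorpdfstring{$Z$}{Z} in terms of the Gaussian model}\label{sec:compare}
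\subsection{Proof of \texorpdfstring{\eqref{eq:compG}}{the first comparison}}
First let $a\in[a_n,1]$ and put $M=\EE\ZG^a$, so that $\e_a\leq n^{-10}M$ by Lemma \ref{lem:susc}. Corollary \ref{cor:tail} applies to each $\pi_u$. By \eqref{eq:interp}, $|\partial_u\sE_a^u1|\leq C(\sE_a^u1+\e_a)$. Hence, uniformly in $u$ and in $|T|\geq3$,
\begin{equation}\label{eq:apriori}
\sE_a^u1\leq CM,\qquad\sE_a^uY_{T,p}^2\leq CM .
\end{equation}
We may assume that $|f|\leq1$. Deleting the vertex $i$ from all overlaps changes $f$ by $O(n^{-2/3})$, so Lemma \ref{lem:two} applies with $\bar f=1$ and $\omega=Cn^{-2/3}$. For each fixed $T$ with $|T|\geq3$, its error term is $O((\sqrt n\,q^2+n^{-1/6}+q)M)=o(M)$. Thus
\[
\sE_z^u[fY_{T,p}^2]=\frac{\sE_z^uf}{1-um_{|T|}\mu_p}+o(M).
\]
By \eqref{eq:apriori}, the terms of \eqref{eq:interp} with $|T|>r_0$ contribute an arbitrarily small multiple of $M$ when $r_0$ is large. We can therefore substitute term by term. Using \eqref{eq:coef}, we get
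\[
\partial_u\sE^u_zf=\Big[\frac12\sum_{r\geq3}\binom zr\sum_p\Big(\frac{m_r\mu_p}{1-um_r\mu_p}-m_r\mu_p\Big)\Big]\sE_z^uf+o(M).
\]
The bracket is bounded, and its integral over $u\in[0,1]$ is $\Lambda(z)$. This proves \eqref{eq:compG} with error $o(M)$. The case $f=1$, $z=a$ shows that $\EE Z^a=\Theta(M)$.

It remains to treat $a<a_n$. Lemma \ref{lem:susc} gives $\EE\ZG^{a_n}\to1$, and then $\EE Z^{a_n}\to1$ since $\Lambda(a_n)\to0$. As $\EE Z^{2a_n}\leq1$, we obtain
\begin{equation}\label{eq:L2}
\EE(Z^{a_n}-1)^2\leq2(1-\EE Z^{a_n})\to0,
\end{equation}
and likewise for $\ZG$. For $a<a_n$, it follows that $\EE Z^a\to1$, and that replacing $z$ by $z+a_n$ changes the main terms on both sides of \eqref{eq:compG} by $o(1)$. This completes the proof. \qed

\subsection{Proof of Theorem \ref{thm:clt}}
The estimate \eqref{eq:hell} follows from Lemma \ref{lem:gaussclt} and \eqref{eq:compG} for $a\geq a_n$, and from \eqref{eq:L2} for $a<a_n$. Let $y_n=y/\sqrt{\log n}$. By \eqref{eq:char}, \eqref{eq:compG} and \eqref{eq:L2}, and because $a_n\log n\to0$,
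\[
\EE Z^{iy_n}=\exp\Big(-\frac{iy_n\log n}{12}-\frac{y^2}{12}\Big)+o(1),\qquad
\EE Z^{1+iy_n}=\exp\Big(\frac{iy_n\log n}{12}-\frac{y^2}{12}\Big)+o(1).
\]
These are the characteristic functions of $\log Z/\sqrt{\log n}$ under $\PP$ and $\PP_1$. \qed

\section{Proof of Proposition \ref{prop:unif}: Uniform bounds for \texorpdfstring{$R_{12}$}{the overlap}}\label{sec:unif}
We first prove the bound for the Gaussian model. We then rule out overlaps of order one in all models, and finally carry the Gaussian bound along the interpolation.

\subsection{The bound for the Gaussian model}
Consider the random graph on $[n]$ whose edges are present independently with probabilities $1-e^{-tB_{ij}}$. Let $\cC$ run over its connected components. The next lemma is proved in the Appendix.

\begin{lemma}\label{lem:graph}
For $\la\in(0,1]$, we have $\EE\prod_{\cC}\cosh(\la|\cC|)\leq C\exp(Cn(\la^{3/2}+\la\tau))$.
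\end{lemma}

\begin{lemma}\label{lem:gausstail}
Proposition \ref{prop:unif} holds for the Gaussian model.
\end{lemma}
\begin{proof}
Fix $D\subset[n]$ and a pair $ij$. Put $x=\s_i\s_j$ and $\gamma=\av{\s_Dx}-\av{\s_D}\av x$. Multiplying $W$ by $1+\theta x$ turns $Z\av{\s_D}^2$ into
\[
Z\,\frac{(\av{\s_D}+\theta\av{\s_Dx})^2}{1+\theta\av x}=(\text{an affine function of }\theta)+\frac{\theta^2Z\gamma^2}{1+\theta\av x}.
\]
For $\pi=\frac t2(\delta_\vartheta+\delta_{-\vartheta})$ with $0\leq\vartheta<1$, applying $\cL$ gives $tZ\gamma^2/(1-\vartheta^2\av x^2)$. This is smallest at $\vartheta=0$. By the left side of \eqref{eq:gen}, $\EE[Z\av{\s_D}^2]$ is therefore nondecreasing along the segment from $t\delta_0$ to $\pi$.

Now let $\vartheta\uparrow1$ with $n$ fixed. The quantity $Z\av{\s_D}^2$, set to zero when $Z=0$, is continuous in the marks and is at most $2^{\#\text{edges}}$. So its expectation converges to that of the model with marks $\pm1$. Under the planted law of that model, the product $\s_i^*\s_j^*$ of uniform labels is revealed with probability $1-e^{-tB_{ij}}$, independently for all pairs. The Gibbs measure is uniform on the configurations that agree with the revealed products. Thus $(\s^1_i\s^2_i)_i$ is given by independent uniform signs on the components $\cC$. Expanding as in Lemma \ref{lem:multi}(i), we conclude that the Gaussian model satisfies
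\[
\sE_1\cosh(\la nR_{12,s})\leq\EE\prod_\cC\cosh(\la|\cC\cap I_s|)\leq C\exp(Cn(\la^{3/2}+\la\tau)).
\]
Taking $\la$ to be a small multiple of $r^2$ gives $\sE_1\one\{|R_{12}|\geq r\}\leq Ce^{-cnr^3}$ for $C\tau\leq r\leq1$. Integrating this tail proves the lemma.
\end{proof}

\subsection{Overlaps of order one}
\begin{lemma}\label{lem:macro}
Fix $\e\in(0,1)$. There is $c(\e)>0$ such that, for large $n$ and all $|T|\geq2$,
\[
\sE_1\one\{|R_{12}|\geq\e\}\leq e^{-n\e^4/25},\qquad\sE_1\one\{|R_T|\geq\e\}\leq e^{-c(\e)n}.
\]
\end{lemma}
\begin{proof}
Let $x_s=nR_{12,s}/n_s$. From \eqref{eq:model}, \eqref{eq:Y} and $\mu_p\leq1$,
\[
\EE[W(\s^1)W(\s^2)]=\exp\Big(t\sum_{i<j}B_{ij}\s_i^{12}\s_j^{12}\Big)\leq\exp\Big(\frac{1+\tau}2\sum_sn_sx_s^2\Big).
\]
For independent uniform $\s^1,\s^2$, each of the at most $(n+1)^K$ values of $(x_s)$ has probability at most $\exp(-\sum_sn_s(x_s^2/2+x_s^4/12))$. Also $\sum_sn_sx_s^4\geq n|R_{12}|^4$ by Jensen's inequality. With $A=\{|R_{12}|\geq\e\}$, we get
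\[
\sE_1\one_A\leq\big(\EE[Z^2\av{\one_A}]\big)^{1/2}\leq\exp(-n\e^4/24+o(n)).
\]
For the second bound, put $\e'=\e/(2K)$ and $\la=(\e')^4/25$. By Lemma \ref{lem:multi}(i) and the first bound, $\sE_1\cosh(\la nR_{T,s})\leq e^{\la n\e'}+1$. Apply Markov's inequality to the events $|R_{T,s}|\geq2\e'$.
\end{proof}

\subsection{Propagation along the interpolation}
For fixed $\e\in(0,1)$ and $0\leq\la\leq\e/50$, define
\[
f=\exp\big(\la n\min(|R_{12}|,\e)^3\big),\qquad\text{so that}\qquad1\leq f\leq e^{n\e^4/50}.
\]
We claim that there are constants $C_0\geq1$ and $\e_1>0$ such that, for every fixed $\e\leq\e_1$ and all large $n$,
\begin{equation}\label{eq:transport}
\partial_u\sE_1^uf\leq C_0\big(\sE_1^uf+\e\,\partial_\la\sE^u_1f\big).
\end{equation}
It is essential that $C_0$ does not depend on $\e$.

Let $\Gamma=\sup_{|T|\geq3}n\,\sE_1^u[f|R_T|^2]$. By \eqref{eq:interp}, the left side of \eqref{eq:transport} is at most $C(\Gamma+\sE_1^uf)$. By Lemma \ref{lem:multi}(ii), we lose only a constant factor by restricting the supremum to $T\subset[6]$. Let $f_i$ be obtained from $f$ by deleting the vertex $i$ from the overlap. Then $|\log f-\log f_i|\leq3\la(|R_{12}|+n^{-1})^2$, and so $|f-f_i|\leq\rho^2f$. Now \eqref{eq:massive} with $k=6$ gives
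\begin{equation}\label{eq:Gamma}
\Gamma\leq C\,\sE_1^uf+Cn\sum_{T\subset[10],\ |T|\geq2}\sE_1^u[f|R_T|^4],
\end{equation}
where $C$ does not depend on $\e$ or $\la$.

For $|T|\geq3$ and any fixed $\e_0$, Lemma \ref{lem:macro} gives
\[
n\,\sE_1^u[f|R_T|^4]\leq\e_0^2\,\Gamma+n\exp(n\e^4/50-c(\e_0)n).
\]
We choose $\e_0$ so small that the terms $\e_0^2\Gamma$ can be absorbed in the left side of \eqref{eq:Gamma}. We then choose $\e_1$ with $\e_1^4/50<c(\e_0)$.

For $|T|=2$, write $f=f(|R_{12}|)$. Since $f$ is nondecreasing, $f(x)y^4\leq f(x)x^4+f(y)y^4$. By the symmetry between replicas and Lemma \ref{lem:macro},
\[
n\,\sE_1^u[f|R_T|^4]\leq2n\,\sE_1^u[f|R_{12}|^4]\leq2\e\,\partial_\la\sE_1^uf+2ne^{-n\e^4/50}.
\]
As $\sE_1^uf\geq1$, these bounds prove \eqref{eq:transport}.

Let $\Phi(u,\e)$ be the value of $\sE_1^uf$ at $\la=\e/50$. We may assume that $N=100C_0$ is an integer. On an interval $[u_0,u_0+1/N]\subset[0,1]$, let $\la=\e/50-C_0\e(u-u_0)$, which decreases to $\e/100$. By \eqref{eq:transport}, the total derivative of $\sE_1^uf$ along this path is at most $C_0\sE_1^uf$. Lowering the cutoff from $\e$ to $\e/2$ only decreases $f$, so
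\[
\Phi(u_0+1/N,\,\e/2)\leq e^{C_0/N}\,\Phi(u_0,\e).
\]
By Lemma \ref{lem:gausstail}, we can fix $\e\leq\e_1$ such that $\Phi(0,\e)\leq Ce^{Cn\tau^3}$. After $N$ steps, we have $\Phi(1,\e')\leq Ce^{Cn\tau^3}$ with the constant $\e'=2^{-N}\e$. Finally, take $c=(\e')^4/50$. By Lemma \ref{lem:macro},
\[
\sE_1e^{cn|R_{12}|^3}\leq\Phi(1,\e')+e^{cn}\,\sE_1\one\{|R_{12}|\geq\e'\}\leq\Phi(1,\e')+1 .
\]
This proves Proposition \ref{prop:unif}. \qed

\section{Extension to the spherical model (Theorem \ref{thm:compare} and Corollary \ref{cor:tw})}\label{sec:sph}
\subsection{Proof of \texorpdfstring{\eqref{eq:compS}}{the second comparison}}
Let $\tilde Z$ be the average of $e^{H-\frac12\Var H}$ over $\{\pm1\}^n$. There the diagonal part of \eqref{eq:sph} is a single Gaussian variable of variance $\frac t2\tr B$, independent of $\ZG$. Hence
\begin{equation}\label{eq:diag}
\EE\tilde Z^z=e^{\frac14z(z-1)t\tr B}\,\EE\ZG^z .
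\end{equation}
Put $X=\tilde Z/\ZS$. The covariance of $H$ is invariant under the group $\prod_sO(n_s)$. We may thus replace $H$ by $H\circ O$, where $O$ is an independent Haar element of this group. This does not change $\ZS$. Writing $\EE_O$ for the average over $O$, we have $\EE_OX=1$. In particular, Jensen's inequality gives
\begin{equation}\label{eq:jensen}
\EE\ZS^a\geq\EE\tilde Z^a\geq c\,\EE\ZG^a .
\end{equation}
We will show that, for $a\in[a_n,1]$,
\begin{equation}\label{eq:X}
\EE\big[\ZS^a|X-1|\big]=o(\EE\ZS^a).
\end{equation}
Since $|X^z-1|\leq C|X-1|$ for all $X>0$, this together with \eqref{eq:diag} and \eqref{eq:compG} proves \eqref{eq:compS} for $a\geq a_n$. The first inequality in \eqref{eq:jensen} shows that \eqref{eq:L2} also holds for $\ZS$, and the case $a<a_n$ follows as before.

Let $\Omega$ be the event that the matrix of the quadratic form $H$ has operator norm at most $C_1$. It does not depend on $O$. The entries have variance $O(1/n)$, so $\PP(\Omega^c)\leq e^{-C_2n}$, where $C_2$ can be made arbitrarily large by increasing $C_1$. Since $\EE\ZS^2\leq e^{Cn}$ and $\EE_O|X-1|\leq2$, we can ensure that $\Omega^c$ contributes at most $e^{-n}$ to \eqref{eq:X}. This is negligible by \eqref{eq:jensen} and Lemma \ref{lem:susc}.

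Fix points $y,y'$ of the product of spheres that are orthogonal within each species. For $x\in[-1,1]^K$, let $y_x$ equal $x_sy+\sqrt{1-x_s^2}\,y'$ on $I_s$, and define
\[
\kappa(x)=\Big(\int e^H\Big)^{-2}\,\EE_O\,e^{H(Oy)+H(Oy_x)} .
\]
Let $p(x)$ be the probability that two independent uniform points of $\{\pm1\}^n$ have normalized overlaps $nR_{12,s}/n_s=x_s$ for all $s$. Let $p_{\mathrm{sph}}(x)\propto\prod_s(1-x_s^2)^{(n_s-3)/2}$ be the corresponding density on the spheres. With $\hat X=X\av{\one\{|R_{12}|\leq q\}}_{\mathrm G}$, we have
\[
\int\kappa\,p_{\mathrm{sph}}=1,\qquad\EE_O\hat X^2\leq\sum_{x:\ \max_s|x_s|\leq Cq}p(x)\kappa(x).
\]
For $x$ in this sum, let $Q_x$ be the box with center $x$ and side lengths $2/n_s$. These boxes have disjoint interiors. By Stirling's formula and $nq^4\to0$, uniformly for $x'\in Q_x$,
\[
p(x)=(1+o(1))\,|Q_x|\prod_s\sqrt{\frac{n_s}{2\pi}}\,e^{-n_sx_s^2/2}=(1+o(1))\,|Q_x|\,p_{\mathrm{sph}}(x').
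\]
On $\Omega$, the function $x'\mapsto H(Oy_{x'})$ has second derivatives $O(n)$ on $Q_x$. Its mean over $Q_x$ thus differs from its value at the center by $O(1/n)$. By Jensen's inequality, $\kappa(x)$ is at most $e^{O(1/n)}$ times the mean of $\kappa$ over $Q_x$. Summing over $x$ gives $\EE_O\hat X^2\leq1+o(1)$ on $\Omega$, with a deterministic error.

Let $\zeta=\EE_O(X-\hat X)\in[0,1]$. On $\Omega$,
\[
\EE_O|X-1|\leq\zeta+\big(\EE_O(\hat X-1)^2\big)^{1/2}\leq\zeta+(2\zeta+o(1))^{1/2}.
\]
Moreover, by Lemma \ref{lem:gausstail},
\[
\EE[\ZS^a\zeta]\leq\big(\EE[\ZS\zeta]\big)^a=\big(\EE[\ZG\av{\one\{|R_{12}|>q\}}_{\mathrm G}]\big)^a\leq Ce^{-canq^3}.
\]
This is $o(\EE\ZS^a)$ by \eqref{eq:jensen} and Lemma \ref{lem:susc}. The Cauchy--Schwarz inequality now gives \eqref{eq:X}, and the proof of Theorem \ref{thm:compare} is complete. \qed

\subsection{Proof of Corollary \ref{cor:tw}}
We use the following theorem from \cite{JKOP2}. Let $A$ be an $n\times n$ GOE matrix with off-diagonal variance $1/n$, let $\beta=1+bn^{-1/3}\sqrt{\log n}$, and let $\mathcal I$ be the average of $\exp(\frac{n\beta}2x^{\top}Ax)$ over unit vectors $x$. Then
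\[
\frac{\log\mathcal I-nF(\beta)+\frac1{12}\log n}{\sqrt{\frac16\log n}}\to\cN(0,1)+\sqrt{\tfrac32}\,b_+\mathrm{TW}_1
\]
with independent summands. Here $F(\beta)=\beta^2/4$ for $\beta\leq1$, and $F(\beta)=\beta-\frac12\log\beta-\frac34$ for $\beta\geq1$.

For one species and $\beta=\sqrt t$, the variable $\ZS$ has the law of $e^{-n\beta^2/4}\mathcal I$. A Taylor expansion gives $n(F(\beta)-\beta^2/4)=-\frac16b_+^3(\log n)^{3/2}+o(1)$. The corollary follows from \eqref{eq:compS} with $z=iy/\sqrt{\log n}$. \qed

\section{Extension to simple graphs (Theorem \ref{thm:sbm})}\label{sec:sbm}
Take one species, $\nu=d\delta_\theta$ and $g=0$. Then $t=1$, and $|\theta|<1$ because $d>1$. Merging parallel edges turns an edge of rate $p=\Theta(1/n)$ into a Bernoulli variable with parameter $1-e^{-p}$. Its squared Hellinger distance from a Bernoulli variable with parameter $p$ is $O(n^{-3})$. Hence the merged graph is within total variation distance $O(n^{-1/2})$ of $G(n,d/n)$ under $\PP$. Under $\PP_1$ it is equally close to the block model, jointly with $\s^*$. This error is negligible in all three statements, so we work with the merged graph and call its edge set $E$.

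The likelihood ratio for simple graphs is $Z'=2^{-n}\sum_\s W'(\s)$, where
\[
W'(\s)=\prod_{ij\in E}(1+\theta\s_i\s_j)\prod_{ij\notin E}\Big(1-\frac{d\theta\s_i\s_j}{n-d}\Big).
\]
Comparing with \eqref{eq:model}, we find that for every $\s$,
\begin{equation}\label{eq:simple}
|\log W'(\s)-\log W(\s)|\leq V:=C\Big(1+\frac{|E|}n+\sum_{i<j}(|\Xi_{ij}|-1)_+\Big).
\end{equation}
Given the labels, the $|\Xi_{ij}|$ are independent Poisson variables of mean $O(1/n)$. So for each fixed $\la$, the expectation of $e^{\la V}$ is bounded under both laws.

\medskip
\noindent\emph{Proof of (i).} This follows from Theorem \ref{thm:clt} and $|\log Z'-\log Z|\leq V$.

\medskip
\noindent\emph{Proof of (ii).} By the Neyman--Pearson lemma, the smallest sum of errors is $\EE\min(Z',1)+O(n^{-1/2})$. For each fixed $\e>0$ we have $\PP(V>\e\log n)=O(n^{-1})$, so it suffices to estimate $\EE\min(Z,1)$. Let $\PP_{1/2}$ be the probability measure proportional to $Z^{1/2}d\PP$. Then
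\[
\EE\min(Z,1)=\EE Z^{1/2}\cdot\EE_{1/2}\,e^{-|\log Z|/2}.
\]
By \eqref{eq:hell}, the first factor is $n^{-1/48+o(1)}$, and $\EE_{1/2}Z^{\pm\delta}=n^{\delta^2/12+o(1)}$ for each fixed $\delta\in(0,\frac12)$. Markov's inequality with small $\delta$ shows that $\log Z/\log n\to0$ in $\PP_{1/2}$-probability. Hence the second factor is $n^{-o(1)}$.

\medskip
\noindent\emph{Proof of (iii).} Let $\Sigma=n^{-1}\av{\s\s^\top}$, and define $\Sigma'$ in the same way from $W'$. Under $\PP_1$ the Gibbs measure is the posterior law of $\s^*$. Therefore the best estimator based on the multigraph achieves $\EE_1\|\Sigma\|$, where $\|\cdot\|$ is the operator norm. The maximum in (iii) is $\EE_1\|\Sigma'\|+O(n^{-1/2})$. Since $\tr\Sigma^2=\av{R_{12}^2}$, Proposition \ref{prop:unif} gives
\[
\EE_1\|\Sigma\|\leq(\sE_1R_{12}^2)^{1/2}\leq Cn^{-1/3}.
\]
The merged graph is a function of the multigraph, so this proves the upper bound.

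For the lower bound, apply Lemma \ref{lem:cubic} with $K=1$ and $u=a=1$. Its first sum vanishes and $h_i^{12}=R_{12}+O(1/n)$. Thus $n\,\sE_1[R_{12}R_{13}R_{23}]\to1$ in the Gaussian model. By \eqref{eq:compG} with $z=1$ and the uniform integrability provided by Proposition \ref{prop:unif}, the same limit holds in the sparse model. That is, $n\,\EE_1\tr\Sigma^3\to1$. By \eqref{eq:simple}, $\|\Sigma\|\leq e^{2V}\|\Sigma'\|$. Also $\tr\Sigma^3\leq\|\Sigma\|^{1/2}(\tr\Sigma^2)^{5/4}$. H\"older's inequality gives
\[
\frac{1-o(1)}n\leq\big(\EE_1\|\Sigma'\|\big)^{1/2}\big(\EE_1e^{4V}\big)^{1/4}\big(\sE_1R_{12}^{10}\big)^{1/4}\leq Cn^{-5/6}\big(\EE_1\|\Sigma'\|\big)^{1/2}.
\]
Hence $\EE_1\|\Sigma'\|\geq cn^{-1/3}$. \qed

\appendix
\section{Technical lemmas}
\subsection{Proof of Lemma \ref{lem:cavity}}
By Lemma \ref{lem:multi}(ii) and \eqref{eq:comparable}, uniformly in $v$ and in $T,T'$ of size at least two,
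\begin{equation}\label{eq:hh}
\sE_a^{(v)}|Fh_i^Th_i^{T'}|\leq C\,\sE_a[|F|\rho^2].
\end{equation}
Let $\phi(v)=\sE_z^{(v)}[F\s_i^S]$. Then $\phi(0)=0$, and only $T=S$ contributes to \eqref{eq:vertex} at $v=0$. Applying \eqref{eq:vertex} to $Fh_i^S$ and using \eqref{eq:hh}, we get
\[
\phi'(0)=m_{|S|}\,\sE_z^{(0)}[Fh_i^S]=m_{|S|}\,\sE_z[Fh_i^S]+O(\sE_a[|F|\rho^2]).
\]
It remains to show that $\phi''=O(\sE_a[|F|\rho^2])$. We cannot simply iterate the series \eqref{eq:vertex}, because the double series need not converge when $\theta_*$ is close to $1$. We use the left side of \eqref{eq:gen} twice instead. With $x=\s_i\s_j$, $y=\s_i\s_{j'}$ and $w=z-k$, it gives
\[
\phi''(v)=\sum_{j,j'\neq i}B_{ij}B_{ij'}\,\EE\Big[Z^z\cL_\theta\cL_{\theta'}\Big\{\Big\langle F\s_i^S\prod_{\alpha\leq k}(1+\theta x^\alpha)(1+\theta'y^\alpha)\Big\rangle P^w\Big\}\Big]
\]
in the model with parameter $v$, where $P=\av{(1+\theta x)(1+\theta'y)}$. Write $P=P_0+\theta\theta'\gamma$, with
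\[
P_0=(1+\theta\av x)(1+\theta'\av y),\qquad\gamma=\av{xy}-\av x\av y .
\]
Both $P$ and $P_0$ lie in $[(1-\theta_*)^2,4]$. By Taylor's formula,
\begin{equation}\label{eq:P}
P^w=P_0^w+w\theta\theta'\gamma P_0^{w-1}+(\theta\theta')^2\gamma^2\psi(\theta,\theta'),
\end{equation}
where $\psi$ is smooth and $|\psi|\leq C$.

In the first two terms of \eqref{eq:P}, the power of $P_0$ is a product of two binomial series, one in $\theta\av x$ and one in $\theta'\av y$. We expand both and represent each Gibbs average by a new replica. This produces monomials
\[
\theta^{|T|}(\theta')^{|T'|}\prod_{\alpha\in T}x^\alpha\prod_{\alpha\in T'}y^\alpha,
\]
whose coefficients, for given $|T|$ and $|T'|$, have total size at most polynomial in $|T|+|T'|$. The operators $\cL_\theta\cL_{\theta'}$ remove the terms with $|T|\leq1$ or $|T'|\leq1$, and replace the remaining powers by $m_{|T|}m_{|T'|}$. The sum over $j,j'$ turns the two products into $\s_i^T\s_i^{T'}h_i^Th_i^{T'}$. By \eqref{eq:hh} and the geometric decay of $m_r$, the total contribution is $O(\sE_a[|F|\rho^2])$.

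On the last term of \eqref{eq:P}, the operator $\cL_\theta\cL_{\theta'}$ divides by $(\theta\theta')^2$ and integrates against $\pi\otimes\pi$. The result is at most $C\av{|F|}\gamma^2$ in absolute value. With $T=\{k+1,k+2\}$,
\[
\sum_{j,j'\neq i}B_{ij}B_{ij'}\gamma^2\leq2\sum_{j,j'\neq i}B_{ij}B_{ij'}\big(\av{\s_j\s_{j'}}^2+\av x^2\av y^2\big)=2\av{(h_i^T)^2}+2\av{\s_i^Th_i^T}^2\leq4\av{(h_i^T)^2}.
\]
Another application of \eqref{eq:hh} completes the proof. \qed

\subsection{Proof of Lemma \ref{lem:graph}}
Mark each vertex independently with probability $1-e^{-\la}$, and let $U$ be the total size of the components that contain a mark. Given the graph, the expectation of $e^{\la U}$ is
\[
\prod_\cC\big(e^{-\la|\cC|}+(1-e^{-\la|\cC|})e^{\la|\cC|}\big)=\prod_\cC(2\cosh(\la|\cC|)-1)\geq\prod_\cC\cosh(\la|\cC|).
\]
So it suffices to bound $\EE e^{\la U}$. By monotonicity we may assume that $t=1+\tau$. We claim that, with $r_0=C_1(\sqrt\la+\tau)$ and $C_1$ large,
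\begin{equation}\label{eq:U}
\PP(U\geq nr)\leq Ce^{-cnr^3}\qquad\text{for }r_0\leq r\leq1 .
\end{equation}
Increasing $C_1$ so that $cr_0^2\geq2\la$, we then get $\EE e^{\la U}\leq e^{\la nr_0}+C$, which proves the lemma.

To prove \eqref{eq:U}, we may assume that $nr^3\geq1$. We start with the marked vertices as the reached set. At each step we explore one reached vertex, by revealing its edges to the vertices not yet reached. By the memoryless property, this process can be realized with independent standard exponential variables $\xi_i$ as follows. If $x\in\{0,1\}^n$ is the indicator of the explored set, then the reached set is
\[
\{i:\xi_i\leq\ell_i\},\qquad\ell_i=\la+t(Bx)_i .
\]
The vector $\ell$ is constant on each species. If $U\geq nr$, consider the time at which $\lceil nr\rceil$ vertices have been explored. Then $\ell_i\leq C_2r$ for all $i$. Define
\[
N_s(h)=\#\{i\in I_s:\xi_i\leq h\},\qquad\mathcal D=\max_s\sup_{h\leq C_2r}|N_s(h)-n_s(1-e^{-h})| .
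\]
Let $w=\sqrt n\,e_1$, so that $Bw=w$ and $c\leq w_i\leq C$. Every explored vertex has been reached, and therefore
\[
w\cdot x\leq\sum_iw_i(1-e^{-\ell_i})+C\mathcal D\leq w\cdot\ell-c\sum_iw_i\ell_i^2+C\mathcal D .
\]
Here $w\cdot\ell=\la\sum_iw_i+(1+\tau)\,w\cdot x$, and $\sum_iw_i\ell_i^2\geq(w\cdot\ell)^2/\sum_iw_i\geq cnr^2$. It follows that
\[
C\mathcal D\geq cnr^2-Cn\la-Cn\tau r\geq cnr^2/2
\]
when $C_1$ is large. The process $e^h(n_s-N_s(h))-n_s$ is a martingale in $h$. At $h=C_2r$ it is a sum of independent bounded centered variables with total variance $O(nr)$. Doob's inequality, applied to the exponential moment bound in Bernstein's inequality, shows that $\mathcal D\geq cnr^2$ has probability at most $C\exp(-c(nr^2)^2/(nr))$. This is \eqref{eq:U}. \qed

\begin{thebibliography}{99}
\bibitem{AB} E. Abbe and E. Boix-Adser\`a, \emph{An information-percolation bound for spin synchronization on general graphs}, Ann. Appl. Probab. \textbf{30} (2020).
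\bibitem{Asp} T. Aspelmeier, \emph{Free-energy fluctuations and chaos in the Sherrington--Kirkpatrick model}, Phys. Rev. Lett. \textbf{100} (2008).
\bibitem{BMP} P. Bourgade, K. Mody, and M. Pain, \emph{Optimal local law and central limit theorem for $\beta$-ensembles}, Comm. Math. Phys. \textbf{390} (2022).
\bibitem{ChenLam} W.-K. Chen and W.-K. Lam, \emph{Order of fluctuations of the free energy in the SK model at critical temperature}, ALEA Lat. Am. J. Probab. Math. Stat. \textbf{16} (2019).
\bibitem{CLSX} Y. Cheng, S.-H. Liu, Q.-M. Shao, and J.-Y. Xu, \emph{Critical-window fluctuations and disorder universality for the Sherrington--Kirkpatrick model}, arXiv:2609.07446.
\bibitem{CL1} E. Collins-Woodfin and H. G. Le, \emph{An edge CLT for the log determinant of Laguerre beta ensembles}, arXiv:2209.03271.
\bibitem{CL2} E. Collins-Woodfin and H. G. Le, \emph{Free energy of the bipartite spherical SK model at critical temperature}, arXiv:2308.15460.
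\bibitem{Com} F. Comets, \emph{A spherical bound for the Sherrington--Kirkpatrick model}, Ast\'erisque \textbf{236} (1996).
\bibitem{DKMZ} A. Decelle, F. Krzakala, C. Moore, and L. Zdeborov\'a, \emph{Asymptotic analysis of the stochastic block model for modular networks and its algorithmic applications}, Phys. Rev. E \textbf{84} (2011).
\bibitem{DK} P. S. Dey and T. Kang, \emph{Fluctuations for the Sherrington--Kirkpatrick spin glass model near the critical temperature}, arXiv:2603.05636.
\bibitem{DH1} H. Du and B. Huang, \emph{Fluctuations of the Sherrington--Kirkpatrick free energy at critical temperature}, arXiv:2607.02172.
\bibitem{DH2} H. Du and B. Huang, \emph{Overlap distribution of the critical Sherrington--Kirkpatrick model}, arXiv:2608.08752.
\bibitem{GT} F. Guerra and F. L. Toninelli, \emph{The high temperature region of the Viana--Bray diluted spin glass model}, J. Stat. Phys. \textbf{115} (2004).
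\bibitem{JKOP1} I. M. Johnstone, Y. Klochkov, A. Onatski, and D. Pavlyshyn, \emph{An edge CLT for the log determinant of Wigner ensembles}, arXiv:2011.13723.
\bibitem{JKOP2} I. M. Johnstone, Y. Klochkov, A. Onatski, and D. Pavlyshyn, \emph{Spin glass to paramagnetic transition and triple point in spherical SK model}, arXiv:2104.07629.
\bibitem{Kos} H. K\"osters, \emph{Fluctuations of the free energy in the diluted SK-model}, Stochastic Process. Appl. \textbf{116} (2006).
\bibitem{LP} G. Lambert and E. Paquette, \emph{Strong approximation of Gaussian $\beta$-ensemble characteristic polynomials: the edge regime and the stochastic Airy function}, arXiv:2009.05003.
\bibitem{Landon} B. Landon, \emph{Free energy fluctuations of the two-spin spherical SK model at critical temperature}, J. Math. Phys. \textbf{63} (2022).
\bibitem{Mas} L. Massouli\'e, \emph{Community detection thresholds and the weak Ramanujan property}, Proceedings of STOC (2014).
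\bibitem{MNS1} E. Mossel, J. Neeman, and A. Sly, \emph{Reconstruction and estimation in the planted partition model}, Probab. Theory Related Fields \textbf{162} (2015).
\bibitem{MNS2} E. Mossel, J. Neeman, and A. Sly, \emph{A proof of the block model threshold conjecture}, Combinatorica \textbf{38} (2018).
\bibitem{PW} Y. Polyanskiy and Y. Wu, \emph{Application of the information-percolation method to reconstruction problems on graphs}, Math. Stat. Learn. \textbf{2} (2019).
\bibitem{Sch} A. Schertzer, \emph{The order of free energy fluctuations in the critical Sherrington--Kirkpatrick model revisited}, arXiv:2606.21360.
\bibitem{Tal} M. Talagrand, \emph{Mean field models for spin glasses}, Volumes I and II, Springer, 2011.
\bibitem{VB} L. Viana and A. J. Bray, \emph{Phase diagrams for dilute spin glasses}, J. Phys. C \textbf{18} (1985).
\end{thebibliography}

\end{document}
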